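# Centered co-circular central configurations are regular polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chenciner asked whether the regular $n$-gon with equal masses is the only central configuration of the Newtonian $n$-body problem whose bodies lie on a circle centered at the center of mass. This was known for $n\le 6$. We prove it for every $n$, and more generally for every potential $r^{-\alpha}$ with $0<\alpha\le1$. We also prove a sharp quantitative form. In any planar central configuration, the variance of the distances to the center of mass controls both the variance of the masses and the squared distance to a regular polygon.

## 1. Introduction

Let $m_1,\dots,m_n>0$, and let $q_1,\dots,q_n\in\mathbb C$ be distinct points with $\sum m_jq_j=0$. They form a *central configuration* for the potential

$$U=\sum_{j<k}\frac{m_jm_k}{|q_j-q_k|^{\alpha}}$$

if, for some real $\lambda$,

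$$\sum_{k\ne j}m_k\frac{q_j-q_k}{|q_j-q_k|^{\alpha+2}}=\lambda q_j\qquad(1\le j\le n).\tag{1}$$

The Newtonian case is $\alpha=1$. The configuration is *centered co-circular* if $|q_1|=\dots=|q_n|$. Equivalently, all bodies travel along the same orbit in the associated rigidly rotating solution.

In his study of choreographies with unequal masses, Chenciner [2] asked:

> Is the regular $n$-gon with equal masses the unique central configuration such that all the bodies lie on a circle, and the center of mass coincides with the center of the circle?

The question dates from 2001 and is Problem 12 in the list of Albouy, Cabral and Santos [1]. It is still stated as a conjecture in the recent paper [5].

### Previous results

The case $n=3$ is classical. Hampton [6] settled $n=4$, and Llibre and Valls [8] treated $n=5$. The best result for unrestricted masses is due to Wang [16]. He obtained a positive answer whenever

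$$\frac1n\sum_{j=1}^{n-1}\csc^\alpha\frac{j\pi}{n}\le 1+\frac\alpha4 .$$

For $\alpha=1$ this gives $n\le6$. For each fixed $\alpha>0$ it covers only finitely many $n$.

For general $n$, the known results need extra hypotheses.

- Perko and Walter [11] showed that if the polygon is regular and $n\ge4$, then the masses are equal.
- Cors, Hall and Roberts [4] proved that given masses in a given cyclic order admit at most one centered co-circular central configuration. This settles the case of equal masses. They also solved the analogous problem for point vortices.
- Corbera and Valls [3] and Tang and Zhu [14, 15] excluded special mass patterns, such as all masses being equal except for one, two or three.

### New results

**Theorem 1.** *Let $n\ge2$ and $0<\alpha\le1$. Every centered co-circular central configuration of $n$ positive masses is a regular $n$-gon with equal masses. In particular, Chenciner's question has a positive answer for every $n$.*

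The second theorem concerns all planar central configurations. Call a configuration *normalized* if $\sum m_j=\sum|q_j|=n$. This can always be achieved by scaling. For a normalized configuration put

$$\sigma_r^2=\frac1n\sum_j(|q_j|-1)^2,\qquad \sigma_m^2=\frac1n\sum_j(m_j-1)^2,$$

$$\Delta^2=\min_{\varphi\in\mathbb R,\ \tau\in \mathfrak S_n}\ \frac1n\sum_j\big|q_{\tau(j)}-e^{i(\varphi+2\pi j/n)}\big|^2 .$$

**Theorem 2.** *Let $n\ge3$ and $0<\alpha\le1$. There are constants $C,\varepsilon>0$, depending only on $n$ and $\alpha$, with the following properties.*

*(a) Every normalized planar central configuration satisfies*

$$\sigma_r^2\ \le\ \sigma_m^2+\Delta^2\ \le\ C\sigma_r^2 .$$

*(b) Let $r_1,\dots,r_n>0$ have mean $1$ and variance less than $\varepsilon^2$. Up to rotation, there is exactly one normalized central configuration $(m,q)$ with $|q_j|=r_j$ for all $j$ and with the arguments of $q_1,\dots,q_n$ in counterclockwise order.*

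By (b), $\sigma_r$ takes arbitrarily small positive values, so the exponent in (a) is sharp. No lower bound on the masses or on the mutual distances is assumed.

### Method

For Theorem 2 we use the approach of Indrei and Nurbekyan [7] to the stability of the polygonal isoperimetric inequality. They describe a polygon by two cyclic sequences, its central angles and its radii. At the regular polygon the Hessian then consists of circulant blocks, which can be diagonalized simultaneously. Compactness turns the resulting local estimate into a global bound on variances. We follow this scheme with central angles and *masses* as the two sequences.

The scheme needs the equality case as an input. In [7] that case is classical, but here it is the open problem itself. To settle it, we write the interaction matrices of any cyclic polygon as integrals of resolvents of weighted cyclic shifts. These resolvents are circulant for the regular polygon, and they have positive entries for every polygon. This gives a minimum principle for the ratio of a mass to an adjacent arc, which proves Theorem 1 (Sections 2–4). One positivity statement, Lemma 3, determines both the sign in this minimum principle and the signature of the circulant Hessian (Section 5). Section 6 proves Theorem 2.

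The comparison in Lemma 4 was suggested by the spacing lemmas used for the weighted Hilbert inequality [9, 12, 17]. Those give upper bounds, with each point weighted by its smaller adjacent gap. We need a lower bound and use the larger gap.

Throughout, $0<\alpha\le1$.

## 2. The equations on the circle

Let $q_j=e^{i\theta_j}$, labelled counterclockwise. Extend the labels to $j\in\mathbb Z$ so that

$$\theta_j<\theta_{j+1},\qquad \theta_{j+n}=\theta_j+2\pi,\qquad m_{j+n}=m_j .$$

Write $d_j=\theta_{j+1}-\theta_j$ for the gaps. Put $f(\theta)=(2\sin(\theta/2))^{-\alpha}$ for $0<\theta<2\pi$, and

$$P_j=\sum_{l=1}^{n-1}m_{j+l}\,f(\theta_{j+l}-\theta_j),\qquad T_j=-\sum_{l=1}^{n-1}m_{j+l}\,f'(\theta_{j+l}-\theta_j).$$

Thus $P_j=\partial U/\partial m_j$ and $m_jT_j=\partial U/\partial\theta_j$. Since

$$\frac{1-e^{i\theta}}{|1-e^{i\theta}|^{\alpha+2}}=\frac12f(\theta)+\frac i\alpha f'(\theta),\tag{2}$$

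the left side of (1) equals $q_j(P_j/2-iT_j/\alpha)$. Hence a centered co-circular central configuration of radius $1$ satisfies

$$P_1=\dots=P_n,\qquad T_1=\dots=T_n=0.\tag{3}$$

### An exponential representation of the kernel

We use the classical integral [10, (5.13.2)]

$$\frac1{2\pi}\int_{-\infty}^{\infty}|\Gamma(a+it)|^2e^{(2y-\pi)t}\,dt=\frac{\Gamma(2a)}{(2\sin y)^{2a}}\qquad(a>0,\ 0<y<\pi).$$

Take $a=\alpha/2$ and $y=\theta/2$, and recall that $|\Gamma(\frac12+it)|^2=\pi/\cosh\pi t$. This gives

$$f(\theta)=\int_0^\infty\frac{\cosh (t(\pi-\theta))}{\cosh \pi t}\,h(t)\,dt,\qquad h(t)=\frac{|\Gamma(\frac\alpha2+it)|^2}{\Gamma(\alpha)\,|\Gamma(\frac12+it)|^2}.\tag{4}$$

In the Newtonian case $h\equiv1$. In general, the product formula [10, (5.8.3)]

$$\left|\frac{\Gamma(a)}{\Gamma(a+it)}\right|^2=\prod_{k\ge0}\Big(1+\frac{t^2}{(a+k)^2}\Big)$$

yields

$$h(t)=h(0)\prod_{k\ge0}\frac{1+t^2/(k+\frac12)^2}{1+t^2/(k+\frac\alpha2)^2}.$$

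Because $\alpha\le1$, the function $h$ is positive and nonincreasing on $[0,\infty)$. Formula (4) may be differentiated under the integral sign, and it shows that $f$ is convex.

Define a measure on $(0,\infty)$ and a constant by

$$d\nu(t)=h(t)\tanh(\pi t)\,dt,\qquad c=\int\frac{2\,d\nu(t)}{e^{2\pi t}-1}=\int_0^\infty h(t)(1-\tanh\pi t)\,dt .$$

Summing two geometric series, we can rewrite (4) as

$$f(\theta)=\int\sum_{k\in\mathbb Z}e^{-t|\theta+2\pi k|}\,d\nu(t).\tag{5}$$

For $t>0$ define the one-sided infinite sums

$$R_j(t)=\sum_{k>j}m_ke^{-t(\theta_k-\theta_j)},\qquad L_j(t)=\sum_{k<j}m_ke^{-t(\theta_j-\theta_k)} .$$

By (5) and its derivative,

$$P_j=\int(R_j+L_j)\,d\nu-c\,m_j,\qquad T_j=\int t\,(R_j-L_j)\,d\nu.\tag{6}$$

The term $-c\,m_j$ removes the contribution of the indices $k\equiv j\pmod n$. In $T_j$ those contributions cancel in pairs. The integrals converge absolutely. Indeed, $R_j$ and $L_j$ decay exponentially as $t\to\infty$, and as $t\to0$ they are $O(1/t)$ while the density of $\nu$ is $O(t)$.

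**Lemma 3.** *Let $K$ be continuous and Lebesgue integrable on $(0,\infty)$. Suppose that $K(t)<1$ for all $t>0$ and that $\int_0^\tau K(t)\,dt\ge0$ for all $\tau>0$. Then*

$$\int K\,d\nu+c>0 .$$

*Proof.* By the definitions of $\nu$ and $c$,

$$\int K\,d\nu+c=\int_0^\infty hK\,dt+\int_0^\infty h\,(1-\tanh\pi t)(1-K)\,dt .$$

The last integral is strictly positive. Since $h$ is nonincreasing, for $0<y<h(0)$ the set $\{t>0:h(t)>y\}$ is an interval $(0,\tau_y)$, with $\tau_y\le\infty$. By Fubini's theorem,

$$\int_0^\infty hK\,dt=\int_0^{h(0)}\int_0^{\tau_y}K(t)\,dt\,dy\ge0.\qquad\blacksquare$$

## 3. A comparison lemma for weighted cyclic shifts

For $s,t,x>0$ set

$$b(s)=\frac{s}{e^s-1},\qquad \beta_t(x)=\frac{x}{e^{tx}-1}=\frac{b(tx)}t .$$

The number $\beta_t(x)=\sum_{l\ge1}xe^{-tlx}$ is the one-sided sum for a lattice whose masses and gaps all equal $x$.

We have $b(s)=\frac s2\coth\frac s2-\frac s2$ and $(x\coth x)''=2(x\coth x-1)/\sinh^2x>0$. So $b$ is strictly convex, and $b'$ increases from $-\frac12$ to $0$. Since $\beta_t'(x)=b'(tx)$, it follows that:

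- $\beta_t$ is convex and strictly decreasing;
- $\beta_t^+(x):=x+\beta_t(x)=e^{tx}\beta_t(x)$ is strictly increasing.

**Lemma 4.** *Suppose that $m_j\ge\max(d_{j-1},d_j)$ for all $j$. Then, for all $j$ and all $t>0$,*

$$R_j(t)\ge\beta_t(m_j),\qquad L_j(t)\ge\beta_t(m_j).$$

*All these inequalities are strict unless $m_k=d_k=2\pi/n$ for every $k$.*

*Proof.* Fix $t$. On $n$-periodic sequences define the weighted cyclic shift

$$(Sv)_j=e^{-td_j}v_{j+1}.$$

The gaps sum to $2\pi$ over a period, so $S^n=e^{-2\pi t}I$. Therefore

$$(I-S)^{-1}=\frac{I+S+\dots+S^{n-1}}{1-e^{-2\pi t}},$$

and every entry of this $n\times n$ matrix is strictly positive.

By definition, $R=S(m+R)$. Put $v_j=R_j-\beta_t(m_j)$. Then

$$
\begin{aligned}
((I-S)v)_j&=e^{-td_j}\beta_t^+(m_{j+1})-\beta_t(m_j)\\
&=e^{-td_j}\big[\beta_t^+(m_{j+1})-\beta_t^+(d_j)\big]+\big[\beta_t(d_j)-\beta_t(m_j)\big].
\end{aligned}
$$

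Both brackets are nonnegative, because $m_{j+1}\ge d_j$ and $m_j\ge d_j$. Hence $v\ge0$. Moreover, every entry of $v$ is positive unless $m_j=d_j=m_{j+1}$ for all $j$. In that case all masses and gaps equal $2\pi/n$.

Reflecting the configuration preserves the hypothesis and exchanges $R$ and $L$. This gives the statement for $L_j$. $\blacksquare$

## 4. Proof of Theorem 1

Scale the circle to have radius $1$, so that (3) holds. These equations are preserved when all masses are multiplied by the same positive constant. Choose the constant so that

$$\min_j\frac{m_j}{\max(d_{j-1},d_j)}=1 .$$

Then Lemma 4 applies, and some mass equals one of its two adjacent gaps. After a cyclic relabelling, and a reflection if necessary, we may assume

$$m_0=d_0=:d,\qquad m_1\ge d .$$

Suppose that the configuration is not a regular polygon with equal masses. We will show that

$$P_0-P_1+d\,T_1>0,\tag{7}$$

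which contradicts (3).

**Step 1: an identity.** Write $s=td$ and

$$A(s)=1-(1+s)e^{-s},\qquad B(s)=s-1+e^{-s}.$$

Both functions are positive for $s>0$. From $R_0=e^{-s}(m_1+R_1)$ and $L_1=e^{-s}(d+L_0)$ we obtain

$$R_0+L_0-R_1-L_1+s(R_1-L_1)=A(s)L_0+B(s)R_1+e^{-s}(m_1-d)-se^{-s}d .$$

Also,

$$(A(s)+B(s))\,\beta_t(d)=s(1-e^{-s})\frac{d}{e^s-1}=se^{-s}d .$$

Thus (6) gives

$$
\begin{aligned}
P_0-P_1+d\,T_1={}&\int A(s)\big(L_0-\beta_t(d)\big)\,d\nu+\int B(s)\big(R_1-\beta_t(d)\big)\,d\nu\\
&+(m_1-d)\Big(\int e^{-s}\,d\nu+c\Big).
\end{aligned}\tag{8}
$$

**Step 2: comparison.** Since $m_0=d$, the strict form of Lemma 4 gives $L_0(t)>\beta_t(d)$ for all $t>0$. So the first integral in (8) is strictly positive. By Lemma 4 and the convexity of $\beta_t$,

$$R_1-\beta_t(d)\ \ge\ \beta_t(m_1)-\beta_t(d)\ \ge\ (m_1-d)\,b'(s).$$

Consequently

$$P_0-P_1+d\,T_1>(m_1-d)\Big(\int K\,d\nu+c\Big),\qquad K(t):=B(s)b'(s)+e^{-s}.\tag{9}$$

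**Step 3: the sign.** Differentiate $(1-e^{-s})b(s)=se^{-s}$ and use $e^{-s}(s+b(s))=b(s)$. This gives

$$(1-e^{-s})b'(s)=e^{-s}-b(s).$$

Since $B(s)=s-(1-e^{-s})$, we conclude that

$$K(t)=sb'(s)+b(s)=\frac{\mathrm d}{\mathrm ds}\big(s\,b(s)\big).$$

The function $K$ is bounded and continuous, and it decays exponentially. It satisfies $K<1$, because $b<1$ and $b'<0$. Finally,

$$\int_0^\tau K(t)\,dt=\tau\,b(\tau d)>0\qquad(\tau>0).$$

By Lemma 3, $\int K\,d\nu+c>0$. Since $m_1\ge d$, the right side of (9) is nonnegative. This proves (7), and with it Theorem 1. $\blacksquare$

## 5. The block circulant Hessian

In this section $d=2\pi/n$. Write $m_j=1+u_j$ and $\theta_j=jd+\xi_j$, with $u$ and $\xi$ periodic. Let $\mathcal L$ be the derivative of $(u,\xi)\mapsto(P,T)$ at $(0,0)$. Since $T=0$ there, $\mathcal L$ is the Hessian of $U$ with respect to masses and angles. Put

$$H=\Big\{v\in\mathbb R^n:\sum_jv_j=0\Big\}.$$

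**Proposition 5.** *The map $\mathcal L$ restricts to an isomorphism of $H\times H$, with $n-1$ positive and $n-1$ negative eigenvalues.*

*Proof.* The two components of $\mathcal L(u,\xi)$ are

$$\delta P_j=\sum_{l=1}^{n-1}\big[f(ld)u_{j+l}+f'(ld)(\xi_{j+l}-\xi_j)\big],$$

$$\delta T_j=-\sum_{l=1}^{n-1}\big[f'(ld)u_{j+l}+f''(ld)(\xi_{j+l}-\xi_j)\big].$$

All four blocks are circulant. The complexification of $H$ has the orthogonal basis $(e^{ij\kappa})_j$, where $\kappa=2\pi k/n$ and $1\le k\le n-1$. Using $f(2\pi-\theta)=f(\theta)$, we find that $\mathcal L$ acts on the mode $\kappa$ by the Hermitian matrix

$$\begin{pmatrix}a_0&-ia_1\\ ia_1&a_2\end{pmatrix},$$

where

$$a_0=\sum_{l=1}^{n-1}f(ld)\cos l\kappa,\qquad a_1=-\sum_{l=1}^{n-1}f'(ld)\sin l\kappa,\qquad a_2=\sum_{l=1}^{n-1}f''(ld)(1-\cos l\kappa).$$

It suffices to prove $a_0a_2-a_1^2<0$.

Put $\gamma=\cos\kappa\in[-1,1)$ and $s=td$. Insert (5) and use

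$$2\sum_{l\ge1}e^{-ls}e^{il\kappa}=\frac{\gamma-e^{-s}+i\sin\kappa}{\cosh s-\gamma}.$$

The terms with $n\mid l$ must be removed. They contribute $c$ in the case of $a_0$, and nothing in the other two cases. We get

$$a_0=\int\frac{\gamma-e^{-s}}{\cosh s-\gamma}\,d\nu-c,\qquad a_1=\int\frac{t\sin\kappa}{\cosh s-\gamma}\,d\nu,\qquad a_2=\int\frac{t^2(1-\gamma)\coth(s/2)}{\cosh s-\gamma}\,d\nu .$$

Since $a_2>0$, it is enough to find a real $y$ with $a_0-2a_1y+a_2y^2<0$. Take $y=\frac d2\cot\frac\kappa2$. Then

$$a_0-2a_1y+a_2y^2=\int g(s,\gamma)\,d\nu-c,\tag{10}$$

where

$$g(s,\gamma)=\frac{\gamma-e^{-s}+(1+\gamma)\big(\frac{s^2}4\coth\frac s2-s\big)}{\cosh s-\gamma}.$$

For fixed $s>0$, this is a fractional linear function of $\gamma$ with no pole on $[-1,1]$. Its maximum on that interval is therefore attained at an endpoint. With $x=s/2$,

$$g(s,-1)=\tanh x-1,\qquad g(s,1)=\coth x-1-\frac{2x}{\sinh^2x}+\frac{x^2\cosh x}{\sinh^3x},$$

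so that

$$g(s,1)-g(s,-1)=\frac{(\sinh x-x\cosh x)^2}{\sinh^3x\,\cosh x}\ge0 .$$

Set $K(t)=-g(td,1)$. We have shown that $g(s,\gamma)\le-K(t)$ and that $K(t)\le1-\tanh x<1$. The function $K$ is bounded and continuous, and it decays exponentially.

Furthermore $g(2x,1)=E'(x)$, where

$$E(x)=x\coth x-x-\frac{x^2}{2\sinh^2x}=\frac12e^{-2x}-\frac12\Big(\frac{x}{\sinh x}-e^{-x}\Big)^2 .$$

Since $E(x)\le\frac12=E(0+)$,

$$\int_0^\tau K(t)\,dt=\frac2d\Big(\frac12-E(\tau d/2)\Big)\ge0 .$$

By Lemma 3, the quantity (10) is at most $-\int K\,d\nu-c<0$. $\blacksquare$

## 6. Proof of Theorem 2

The space of normalized configurations is not compact, because masses can tend to zero and bodies can collide. We first show that neither happens as $\sigma_r\to0$. The argument for collisions is in the spirit of Shub's lemma [13].

**Lemma 6.** *Along any sequence of normalized planar central configurations of $n$ bodies with $\sigma_r\to0$, we have $\sigma_m\to0$ and $\Delta\to0$.*

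*Proof.* Masses and positions are bounded, so it suffices to treat a subsequence along which they converge. Let $p_1,\dots,p_N$ be the distinct limit positions. They lie on the unit circle. Let $I_a$ be the set of indices $j$ with $q_j\to p_a$, and let $M_a\ge0$ be the limit of $m(I_a):=\sum_{j\in I_a}m_j$. Then $\sum M_a=n$ and $\sum M_ap_a=0$, so at least two of the $M_a$ are positive.

Average (1) over $j\in I_a$ with weights $m_j/m(I_a)$. The interactions within $I_a$ cancel, and the remaining terms on the left converge. The weighted average of the $q_j$ tends to $p_a\neq0$. Hence $\lambda$ tends to a finite limit $\lambda_*$, and

$$\sum_{a'\ne a}M_{a'}\frac{p_a-p_{a'}}{|p_a-p_{a'}|^{\alpha+2}}=\lambda_*p_a\tag{11}$$

for every $a$, including those with $M_a=0$. By Theorem 1, the points of positive mass form a regular $N'$-gon with equal masses $\mu$, for some $N'\ge2$.

*No $M_a$ vanishes.* Suppose that $M_a=0$. Rotate so that the points of positive mass are the $N'$-th roots of unity and $p_a=e^{iy}$ with $0<y<2\pi/N'$. The function

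$$\psi(x)=\mu\sum_{k=1}^{N'-1}f(2\pi k/N'-x)$$

is even and convex for $|x|<2\pi/N'$. Thus $\psi(y)\ge\psi(0)$. By (2), the radial parts of (11) at the points $1$ and $e^{iy}$ read

$$\psi(0)=2\lambda_*,\qquad \mu f(y)+\psi(y)=2\lambda_* .$$

This is impossible, since $\mu f(y)>0$.

*Each $I_a$ has one element.* Suppose that $|I_a|\ge2$. By (1) and the boundedness of $\lambda$, the vectors

$$F_j=\sum_{k\in I_a\setminus\{j\}}m_k\frac{q_j-q_k}{|q_j-q_k|^{\alpha+2}}\qquad(j\in I_a)$$

remain bounded. Choose $j,l\in I_a$ so that $\delta=|q_j-q_l|$ is maximal, and let $w=(q_j-q_l)/\delta$. For each $k\in I_a$, the Euclidean inner products $\langle w,q_j-q_k\rangle$ and $\langle w,q_k-q_l\rangle$ are nonnegative and sum to $\delta$. All distances within $I_a$ are at most $\delta$. Hence

$$\langle w,F_j-F_l\rangle\ge m(I_a)\,\delta^{-\alpha-1}.$$

The right side tends to infinity, because $\delta\to0$ and $M_a>0$. This is a contradiction.

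Thus $N'=N=n$ and $\mu=1$, which proves the lemma. $\blacksquare$

**Local analysis.** For small $(u,\xi,\rho)\in H^3$, put

$$m_j=1+u_j,\qquad q_j=(1+\rho_j)e^{i(2\pi j/n+\xi_j)},\tag{12}$$

and

$$W_j=\frac1{q_j}\sum_{k\ne j}m_k\frac{q_j-q_k}{|q_j-q_k|^{\alpha+2}} .$$

Grouping the terms in pairs gives the identities

$$\sum_jm_j|q_j|^2W_j=U>0,\qquad \sum_jm_jq_jW_j=0 .$$

If all $W_j$ are equal, the first identity shows that their common value is real and positive. The second then shows that $\sum m_jq_j=0$. So (12) is a normalized central configuration, with center of mass at the origin, if and only if all $W_j$ are equal.

Let $\Pi$ be the orthogonal projection of $\mathbb R^n$ onto $H$, and define

$$\Phi(u,\xi,\rho)=\big(2\,\Pi\operatorname{Re}W,\ -\alpha\,\Pi\operatorname{Im}W\big)\in H\times H .$$

This map is smooth near the origin, and $\Phi(0,0,0)=0$. Its zeros are exactly the central configurations of the form (12). By (2), $\Phi(u,\xi,0)=(\Pi P,\Pi T)$. By Proposition 5, the derivative of $\Phi$ with respect to $(u,\xi)$ at the origin is invertible.

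The implicit function theorem now shows that, in a neighborhood $\mathcal N$ of the origin, the zero set of $\Phi$ is the graph of a smooth map $(u,\xi)=z(\rho)$. This map is defined for all small $\rho\in H$ and satisfies

$$|z(\rho)|\le C_1|\rho|.\tag{13}$$

**Conclusion.** By Lemma 6, if $\varepsilon$ is small enough, every normalized central configuration with $\sigma_r<\varepsilon$ can be relabelled and rotated into the form (12) with $(u,\xi,\rho)\in\mathcal N$. The rotation is chosen so that $\sum\xi_j=0$. No relabelling is needed if the bodies are already in counterclockwise order. After decreasing $\varepsilon$ if necessary, the description of the zero set as a graph gives both existence and uniqueness in (b).

Since $|\rho|^2=n\sigma_r^2$, estimate (13) gives $\sigma_m^2+\Delta^2\le C_2\sigma_r^2$ whenever $\sigma_r<\varepsilon$. If $\sigma_r\ge\varepsilon$, the bounds $m_j\le n$ and $|q_j|\le n$ give

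$$\sigma_m^2+\Delta^2\le 2(n+1)^2\le 2(n+1)^2\varepsilon^{-2}\sigma_r^2 .$$

Finally, $|q-e^{i\varphi}|\ge\big||q|-1\big|$ for all $q$ and $\varphi$, so $\Delta\ge\sigma_r$. This proves (a). $\blacksquare$

## 7. Remarks

1. Theorem 1 remains true if one more body, of arbitrary mass, sits at the center of the circle. For the bodies on the circle, its attraction only changes the value of $\lambda$ in (1).

2. The hypothesis $\alpha\le1$ enters only through the monotonicity of $h$. That monotonicity fails for $\alpha>1$, and we make no claim in that range.
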